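\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,tcolorbox}
\usepackage{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\myparagraph}[1]{\smallskip\noindent\textbf{#1}}

\title{Distributed Packet Scheduling below the Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
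\maketitle

\begin{abstract}
Leighton, Maggs, and Rao proved that packets on simple paths of congestion $C$ and dilation $D$ can be delivered in $O(C+D)$ steps. They left open whether a distributed algorithm can do as well. The bound of Ostrovsky and Rabani, $O(C+D+\log^{1+\varepsilon}n)$, dates from 1997.

We study this question when nodes know the paths through them and may exchange $O(\log n)$-bit control messages. We show that the factor lost against the optimal schedule is $(\log\log n)^{\Theta(1)}$; earlier algorithms lose about $\sqrt{\log n}$. Our algorithms take $O(C+D\cdot\poly\log\log n)$ steps and $O(C+D+\sqrt{\log n}\cdot\poly\log\log n)$ steps. Our lower bound rules out $O(C+D+\log^{o(1)}n)$ steps, even with unbounded messages and on forests of degree three.
\end{abstract}

\tableofcontents

\section{Introduction}
In store-and-forward routing, every packet follows a given path, and a link can carry one packet per step. The \emph{congestion} $C$ is the largest number of paths on a link, and the \emph{dilation} $D$ is the length of the longest path. Every schedule needs $\max\{C,D\}$ steps. In one of the best known applications of the Lov\'asz Local Lemma (LLL), Leighton, Maggs, and Rao \cite{LMR94} showed that $O(C+D)$ steps suffice, whatever the size $n$ of the instance. A central planner can find such a schedule in polynomial time \cite{LMR99}.

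The original paper left open whether the network can achieve $O(C+D)$ by itself; see \cite{OR97}. It gave a randomized protocol that takes $O(C+D\log n)$ steps. Rabani and Tardos \cite{RT96} improved this to $O(C)+(\log^*n)^{O(\log^*n)}D+\poly\log n$, and Ostrovsky and Rabani \cite{OR97} to $O(C+D+\log^{1+\varepsilon}n)$. All of these bounds are at least logarithmic. Even combined with the trivial bound $CD$, they exceed the optimum by a factor of about $\sqrt{\log n}$ when $C$ and $D$ are near $\sqrt{\log n}$.

Call $\alpha(n)$ the \emph{overhead} of an algorithm if it delivers all packets within $\alpha(n)\cdot(C+D)$ steps with high probability, counting the time spent on planning.

\begin{tcolorbox}
We show that the best overhead of a message-passing algorithm for packet scheduling is $(\log\log n)^{\Theta(1)}$. Constant overhead is possible once $C+D\ge\log^{1/2+o(1)}n$.
\end{tcolorbox}

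\myparagraph{The model.}
Packets are indivisible, as in \cite{LMR94}. In each step a link carries at most one packet and, as in the \CONGEST model, one control message of $O(\log n)$ bits. Each node has a routing table, which lists the packets that will pass through it together with their previous and next links. The tables are not needed in networks of constant degree (Remark~\ref{rem:tables}). The protocols of \cite{LMR94,RT96,OR97} are \emph{on-line}: a node decides from the packets that it has seen. Our model is stronger, and we claim no improved on-line protocol. Our lower bound holds in both models.

\myparagraph{Example LLL (Random Delays).}
Let $C,D\le K$ and consider the following process.
\begin{quote}
\emph{Each packet waits at its source for a uniformly random time below $K$ and then moves without stopping. There is a bad event for each link and each time window of length $w$. It holds if at least $6w$ packets reach the link in that window.}
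\end{quote}
A bad event has probability $2^{-\Omega(w)}$ and depends on $\poly(K)$ others. So this is an LLL for $w\gg\log K$, and solving it is the first step in \cite{LMR94}. Two obstacles prevent us from calling a distributed LLL solver. The first is \emph{bandwidth}: all $C$ packets on a link must talk to their events over that link. The second is \emph{latency}: a variable can be $D$ links away from its events. An algorithm with $O(K)$ steps thus has time for only a constant number of rounds on the dependency graph, even if messages are unbounded.

\subsection{Our Contributions: Scheduling Algorithms}
\begin{tcolorbox}
Our first algorithm delivers all packets in $O(C+D\cdot\poly\log\log n)$ steps (formal statement in Theorem~\ref{thm:mult}).
\end{tcolorbox}

It builds on the \emph{disjoint variable set LLLs} of Halld\'orsson, Maus, and Peltonen \cite{HMP24}. Their idea is to give every event two separate sets of variables. Sampling the first set settles everything except small components. These are then solved with the second set, which is still unconditioned, by packing many independent trials into each message. We observe that in scheduling a second set of variables can always be created, by reserving a second time window. This only doubles the length of the schedule.

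\begin{tcolorbox}
Our second and main algorithm delivers all packets in $O(C+D+\sqrt{\log n}\cdot\poly\log\log n)$ steps (formal statement in Theorem~\ref{thm:add}).
\end{tcolorbox}

This algorithm also overcomes the latency obstacle. It withdraws packets from their first window in the order of time, which sorts them into few groups that can choose their second delays independently. To our knowledge, no sublogarithmic additive term was known even with unbounded messages.

\subsection{Our Contribution: A Lower Bound}
\begin{tcolorbox}
Every distributed algorithm has overhead $\Omega(\sqrt{\log\log n/\log\log\log n})$, and none delivers all packets in $O(C+D+\log^{o(1)}n)$ steps. This holds with unbounded messages (formal statement in Theorem~\ref{thm:lower}).
\end{tcolorbox}

So no amount of bandwidth recovers the bound $O(C+D)$ of \cite{LMR94}. Two gaps remain. We determine the overhead only up to a polynomial, and we place the best additive term only between $\log^{o(1)}n$ and $\log^{1/2+o(1)}n$. We also do not try to keep buffers of constant size.

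\subsection{Further Related Work}
The theorem of \cite{LMR94} has simpler proofs \cite{Rot13}, versions with better constants \cite{HS19}, and has been studied in the dynamic setting \cite{HMRST26}. On-line protocols with $O(C+D+\log n)$ steps are known for leveled networks of depth $D$ \cite{LMRR94} and for shortest paths \cite{MV99}. Ghaffari \cite{Gha15} extended random delays from packets to arbitrary \CONGEST algorithms, using low-diameter clusters to share randomness. Haeupler, Patel, Roeyskoe, Stein, and Zuzic \cite{HPRSZ24} obtained polylogarithmic overhead deterministically when the paths come from a known set of polynomial size.

Shattering goes back to Beck \cite{Beck91} and entered distributed computing with \cite{BEPS16}. Flin, Ghaffari, Halld\'orsson, Maus, and Nolin \cite{FGHMN26} recently solved every LLL with a suitable polynomial criterion in $\poly\log\log n$ rounds of \LOCAL. Applied to random delays, their solver gives overhead $\poly\log\log n$ if messages are unbounded. It addresses neither of the two obstacles above. The \CONGEST solvers of \cite{MU21,HMP24} assume that variables lie within constant distance of their events. We therefore use the method of \cite{HMP24} and not its theorems.

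\myparagraph{Notation.}
We write $[a]=\{0,\dots,a-1\}$. Logarithms are binary and $n$ is sufficiently large. Throughout,
\[
L=\lceil\log n\rceil,\qquad \lambda=\lceil\log L\rceil,\qquad k=\text{the power of two in }[\lambda^2,2\lambda^2).
\]
With high probability (w.h.p.) means with probability $1-O(1/n)$. Every w.h.p.\ statement in Sections~\ref{sec:two}--\ref{sec:fine} in fact fails with probability $O(n^{-2})$.

\subsection{Outline of the rest of the paper}
Section~\ref{sec:def} fixes the model, and Section~\ref{sec:overview} states the theorems and explains the ideas. Section~\ref{sec:two} proves Theorem~\ref{thm:mult}. Sections~\ref{sec:sweep} and~\ref{sec:fine} prove Theorem~\ref{thm:add}, and Section~\ref{sec:lower} proves the lower bound. The results that we cite are stated in Appendix~\ref{app}.

\section{Distributed Packet Scheduling (Definitions)}
\label{sec:def}

\subsection{Instances and Algorithms}
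An instance is an undirected network with at most $n$ nodes, together with at most $n$ packets. A \emph{link} is an edge with a direction. Each packet has a simple path, starts at the first node of that path, and carries its description. Nodes and packets have unique $O(\log n)$-bit IDs. Nodes know $n$, upper bounds $C$ and $D$, and their routing tables. They have private random bits and unbounded buffers.

In a step, every link carries at most one packet and one $O(\log n)$-bit control message. (Giving the two separate steps would cost a factor two.) A packet cannot be split or sent inside control messages.

\begin{definition}[normal instance]
An instance is \emph{normal} if $C,D=O(L)$, every node lies on at most $C$ paths, every node and edge lies on some path, and nodes know their positions on their paths.
\end{definition}

In a normal instance we only require $n$ to bound the number of packets. The paths then have total length $O(nL)\le n^2$.

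\begin{lemma}
\label{lem:normal}
It suffices to prove Theorems~\ref{thm:mult} and~\ref{thm:add} for normal instances, with failure probability $O(n^{-2})$.
\end{lemma}
\begin{proof}
First let $C,D=O(L)$. Replace each node by one copy for every used link at that node. Join two copies if their links are consecutive on some path. Now every node lies on at most $C$ paths, and the dilation is at most $2D$. A node simulates its copies and the edges between them for free. To find the positions, every source sends a one-bit signal that advances one link per step; this takes $O(L)$ bits per link and step. The result is a normal instance.

Now let $K=\max\{C,D\}>L$. For both theorems it is enough to use $O(K)$ steps. If $K\ge L^2$, use Theorem~\ref{thm:OR}. Otherwise cut every path into pieces of at most $L$ links. Each packet picks a uniform $\delta\in[\lceil K/L\rceil]$ and travels its $j$-th piece in stage $\delta+j$. By Lemma~\ref{lem:chernoff}, w.h.p.\ each of the $O(K/L)$ stages has congestion $O(L)$.

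At the start of a stage, the nodes must learn which packets take part. Each such packet sends a token along its piece. The token starts at a uniform time in $[L]$ and never waits. On a link it is encoded by the rank of its packet among the at most $L^2$ packets of that link, which takes $O(\lambda)$ bits. The number of tokens on a link in a step is a sum of independent indicators with mean $O(1)$. By Lemma~\ref{lem:chernoff} it is $O(L/\lambda)$ w.h.p., so the tokens fit into one message. Now the first case and Theorem~\ref{thm:add} complete the stage in $O(L)$ steps.
\end{proof}

\begin{remark}
\label{rem:tables}
Suppose that the network has constant degree and that packets carry their paths as sequences of port numbers. Then routing tables are unnecessary. If $C,D=O(L)$, each source streams this sequence along the path at one symbol per step, and each node removes the first symbol and forwards the rest. A link carries $O(L)$ streams, which it lists in the order of their creation. This builds the tables in $O(D)$ steps. For all larger $C$ or $D$, use the stages above and build the tables in each stage.
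\end{remark}

From here to the end of Section~\ref{sec:fine}, all instances are normal. We can then reserve $\lceil L/C\rceil$ bits of every control message for each packet on the edge. Pipelining gives the following primitive.

\begin{observation}
\label{obs:pipe}
Let every path be cut into segments of at most $h$ links. In $O(h+bC/L)$ steps, all segments can simultaneously compute the bitwise OR of $b$-bit strings held by their nodes and announce it to their nodes. In particular, they can broadcast $b$ bits. They can also pass along a counter of $O(1)$ bits in $O(h)$ steps.
\end{observation}

\subsection{Timetables}
A \emph{hop} is a pair consisting of a packet and a link on its path. Since paths are simple, the hops on one link belong to different packets.

\begin{definition}[timetable]
A \emph{timetable} $\tau$ of length $T$ gives each hop a time in $[T]$, such that times strictly increase along every path. It is \emph{$(w,\sigma)$-smooth} if every link has at most $\sigma w$ hops in every interval of $w$ consecutive times. The time of a hop is known to both ends of its link.
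\end{definition}

A timetable may put several hops on a link at the same time. If $C,D\le K$, numbering the links of each path from zero gives a $(K,1)$-smooth timetable of length $K$. As in \cite{LMR94}, the aim is to lower $w$ while $\sigma$ and $T/K$ stay bounded.

\section{Technical Overview \& Technical Contributions}
\label{sec:overview}

\subsection{Two Chances for Every Packet}
$\blacktriangleright$ We give each packet two time windows, with a random delay for each. We sample the first delays and \emph{retract} the packets that meet an overload. Their paths form components of size $\poly\log n$, in which we compute a network decomposition. Each cluster tries many choices of second delays for its packets at once and keeps a good one. $\blacktriangleleft$

This is the scheme of \cite{HMP24}. Parallel trials after shattering appear earlier in \cite{Gha19}, and separate capacity for delayed packets is used in \cite{RT96,OR97}. In contrast to \cite{HMP24}, we need not process the colors of the decomposition one after another. Loads add up, so all clusters act at once, at the price of $O(\lambda)$ extra load for each cluster that uses a link.

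\begin{theorem}
\label{thm:mult}
There is a randomized distributed algorithm with $O(\log n)$-bit control messages that w.h.p.\ delivers all packets in $O(C+D\cdot(\log\log n)^9)$ steps.
\end{theorem}

\subsection{Retraction in the Order of Time}
In $O(K)$ steps we can only afford clusters that are separated by distance $F=K/\poly(\lambda)$. A path can cross many of these clusters, so their separation no longer limits how many of them send packets over one link.

$\blacktriangleright$ We simulate the first window in frames of length $F$. When a link sees a crowd of $6F$ remaining packets in a frame, it retracts the whole crowd. We group the retracted packets by the frame and the cluster in which this happened. $\blacktriangleleft$

Groups whose clusters have the same color are witnessed by \emph{disjoint} crowds. Each crowd has probability $2^{-\Omega(F)}$, so a link meets only $O(L/F)$ groups per color. The extra load is $O(\lambda^2L/F)$, which is $O(F)$ for $F\ge\lambda\sqrt L$. This is the origin of the square root. That dropping whole crowds yields disjoint witnesses is also used in the ``bad patterns'' of \cite{HPRSZ24}, and \cite{FGHMN26} similarly bound the number of independent failures near a node.

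\subsection{From Small Windows to Single Steps}
These two tools give a $(k,O(1))$-smooth timetable. Reaching constant windows takes a growing number of further refinements, so we can no longer lose a constant factor in each. We use refinements in the style of \cite{LMR94,Rot13} and run the Moser--Tardos algorithm \cite{MT10} on them for as long as we can afford. Some events stay violated, and we leave them so. A delay sequence argument, as in \cite{LMRR94}, shows that they cost little time.

\begin{theorem}
\label{thm:add}
There is a randomized distributed algorithm with $O(\log n)$-bit control messages that w.h.p.\ delivers all packets in $O(C+D+\sqrt{\log n}\cdot(\log\log n)^{11})$ steps.
\end{theorem}

\subsection{Fast Schedules Orient Trees}
Let every packet cross $m$ checkpoints, each shared by $K$ packets. If a packet arrives by time $mK/2$, then for some $i$ it crosses its $i$-th checkpoint in the $i$-th interval of length $K/2$. At most half of the packets of a checkpoint can do so there. Hence a fast schedule gives a sinkless orientation of the incidence graph of packets and checkpoints, which cannot be found locally \cite{BFH16}.

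\begin{theorem}
\label{thm:lower}
There is a constant $c>0$ with the following property. Let $2\le K\le\log n$, and consider any randomized distributed algorithm with unbounded messages and IDs from $[n^3]$. There is an instance with $C,D\le K$, on a forest of maximum degree three, on which with probability at least $1/2$ the algorithm needs at least
\[
c\,K\cdot\min\left\{\frac{K}{\log K},\ \sqrt{\frac{\log\log n}{\log K}}\right\}
\]
steps. This holds even if nodes know the complete paths of the packets that pass through them.
\end{theorem}

Taking $K=\lambda$ gives overhead $\Omega(\sqrt{\lambda/\log\lambda})$. For any $f(n)=\log^{o(1)}n$, taking $K=\max\{\lceil f(n)\rceil,\lambda\}$ gives $\omega(K)$ steps, which rules out $O(C+D+f(n))$.

\section{Refinement with Disjoint Variable Sets}
\label{sec:two}
Let $w\ge w'\ge3\lambda$ be powers of two and let $\sigma\ge1$ be a constant. We are given a $(w,\sigma)$-smooth timetable $\tau$ whose length $T\le L^2$ is a multiple of $w$. \emph{Block} $\beta$ is the interval $[\beta w,(\beta+1)w)$. The hops of one packet in one block form a \emph{segment}. Let $h$ be a known bound on the number of hops in a segment.

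Each segment $s$ has two variables $X_s,Y_s\in[w]$. Its hops move together. If $s$ lies in block $\beta$, then a hop at time $t$ moves to
\[
t+3\beta w+X_s\quad\text{(first chance)}\qquad\text{or}\qquad t+3\beta w+2w+Y_s\quad\text{(second chance)}.
\]
The two chances occupy the two halves of $[4\beta w,4(\beta+1)w)$. Whichever chance and value each segment takes, we obtain a timetable of length $4T$. The gap between consecutive hops of a packet never shrinks.

A \emph{cell} is a link together with an interval $[iw',(i+1)w')$ of new times. Each link has at most $L^2$ cells, and each cell belongs to one chance of one block. At most $\sigma w$ segments of that block use the link. With uniform variables each of them lands in the cell with probability at most $w'/w$, so the expected load of the cell is at most $\sigma w'$.

\myparagraph{Algorithm:} The rules for retraction and grouping, and a distance $\rho$, will be chosen in each application.
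\begin{itemize}
\item \textbf{Initial sampling:} Sample all $X_s$ uniformly. A first-chance cell is \emph{overloaded} if at least $6\sigma w'$ hops land in it. A segment with a hop in an overloaded cell is \emph{endangered}. Let $H$ be the subgraph formed by the endangered segments.
\item \textbf{Retraction:} Retract some endangered segments, so that fewer than $6\sigma w'$ hops remain in every first-chance cell. All other segments take their first chance.
\item \textbf{Grouping:} Apply Theorem~\ref{thm:ND} with cluster distance $\rho$ to each component of $H$. Partition the retracted segments into \emph{groups}. A group is named by a cluster and an index in $[M]$. Each of its segments contains a \emph{contact} node that lies in this cluster and knows the name.
\item \textbf{Post-shattering:} Each group chooses the values $Y_s$ of its segments, and they take their second chance.
\end{itemize}
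The initial sampling takes $O(C+h)$ steps by Observation~\ref{obs:pipe}.

\myparagraph{Analysis of the post-shattering phase.}
We bound the components of $H$ first, and then the load that the groups create.

\begin{lemma}[shattering]
\label{lem:shatter}
W.h.p.\ every component of $H$ has at most $L^{12}$ nodes.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the graph on the packets in which two packets are adjacent if their paths share a node. Its degree is at most $C(D+1)\le L^3$. Call a packet \emph{bad} if it has an endangered segment. A cell is overloaded with probability at most $2^{-6w'}\le L^{-18}$ by Lemma~\ref{lem:chernoff}, and a path has at most $L^4$ cells. So a packet is bad with probability at most $L^{-14}$. This event depends only on the variables of the packet and its neighbors in $\Gamma$. Packets at pairwise distance at least three are therefore bad independently.

Let $a=3L$. A connected set of $aL^9$ packets contains $a$ packets that have pairwise distance at least three and are connected in $\Gamma^3$: keep adding a packet at distance exactly three from those chosen. There are at most $n(3L^9)^a$ connected sets of size $a$ in $\Gamma^3$. Hence a connected set of $aL^9$ bad packets exists with probability at most $n(3L^{-5})^a\le n^{-2}$. The packets of a component of $H$ are bad and connected in $\Gamma$, and each path has $O(L)$ nodes.
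\end{proof}

So the decomposition takes $O(\rho\lambda^9)$ steps. It has $O(\lambda)$ colors, its trees have diameter $O(\rho\lambda^3)$, and each edge lies in $O(\lambda^4)$ trees.

\begin{lemma}[parallel trials]
\label{lem:trials}
Suppose that every link is used by at most $g$ groups. In $O(C+h+\rho\lambda^7+M\lambda^4)$ steps we can choose the values $Y_s$ so that w.h.p.\ every second-chance cell has load at most $6\sigma w'+20g\lambda$.
\end{lemma}
\begin{proof}
The first node of each retracted segment draws $R=\lceil L/\lambda\rceil$ independent uniform candidates for $Y_s$, one for each \emph{trial}. The candidates and the name of the group take $O(L)$ bits. So all nodes of the segment learn them in $O(C+h)$ steps.

For a group $Q$ and a second-chance cell $z$, let $\mu_{Q,z}$ be the expected number of hops of $Q$ in $z$. A trial is \emph{bad for $Q$} if it puts at least $6\mu_{Q,z}+20\lambda$ hops of $Q$ into some cell $z$. The group lies in one component of $H$, which has at most $L^{14}$ used links and hence at most $L^{16}$ cells. By Lemma~\ref{lem:chernoff}, a trial is bad for $Q$ with probability at most $L^{16}2^{-20\lambda}\le2^{-4\lambda}$. All its trials are bad with probability at most $n^{-4}$. There are at most $n^2$ groups, so w.h.p.\ each has a good trial.

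The tail of a link can compute $\mu_{Q,z}$ and test all trials for the cells of that link. This gives an $R$-bit string of failures for each group on the link. We take the OR of these strings along each segment. We then take the OR over the contacts of each group, using the tree of its cluster. The root picks the first good trial, and its index travels back the same way. A tree pipelines $M$ messages and shares each edge with $O(\lambda^4)$ trees, so the work on the trees takes $O(\lambda^4(\rho\lambda^3+M))$ steps.

Finally, $\sum_Q\mu_{Q,z}\le\sigma w'$, and at most $g$ groups contribute to $z$.
\end{proof}

\begin{lemma}
\label{lem:mid}
Let $w\ge k$. In $O(C+h\lambda^9)$ steps we can w.h.p.\ turn $\tau$ into a $(k,O(1))$-smooth timetable of length $4T$, without shrinking any gap between consecutive hops of a packet.
\end{lemma}
\begin{proof}
Take $w'=k$, $\rho=2h$ and $M=1$. Retract all endangered segments. The contact of a segment is its first node, and its group is the cluster of that node. If two retracted segments share a link, their contacts are within distance $2h$ in $H$. So a link is used by at most one group per color, and $g=O(\lambda)$. By Lemma~\ref{lem:trials}, every cell has load $O(k+\lambda^2)=O(k)$. An interval of $k$ times meets at most two cells of a link.
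\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Give the hops of each packet the times $0,k,2k,\dots$. Let $w=T$ be the least power of two that is at least $\max\{C,Dk\}$. This timetable is $(w,1)$-smooth. Apply Lemma~\ref{lem:mid} with $h=D$, and cut the result into intervals of $k$ times. An interval contains at most one hop of each packet and $O(k)$ hops on each link, so it can be executed in $O(k)$ steps. Planning takes $O(C+D\lambda^9)$ steps, and execution takes $O(T)=O(C+D\lambda^2)$ steps.
\end{proof}

\section{Retraction in the Order of Time}
\label{sec:sweep}
In this section and the next, let $K$ be the least power of two with
\[
K\ge\max\{C,\ D,\ \lambda^{11}\sqrt L\}.
\]
Thus $K=O(L)$, and our goal is to deliver all packets in $O(K)$ steps. Let $m$ be the power of two in $[\lambda^9,2\lambda^9)$ and let $F=K/m$. Note that $F\ge\lambda\sqrt L$ and $F\lambda^9\le K$.

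\begin{lemma}
\label{lem:top}
In $O(K)$ steps we can w.h.p.\ compute an $(F,O(1))$-smooth timetable of length $4K$.
\end{lemma}

We number the links of each path from zero and run the algorithm of Section~\ref{sec:two} with $T=w=h=K$, $\sigma=1$ and $w'=F$. There is a single block, so segments are whole paths. For $t\in[2m]$, \emph{frame} $t$ is the interval $[tF,(t+1)F)$. The first-chance hops of a packet in a frame form a subpath of at most $F$ links, which we call its \emph{leg} in that frame.

\myparagraph{Algorithm:} We use the following rules.
\begin{itemize}
\item \textbf{Retraction:} Process the frames $t=0,\dots,2m-1$ in order. The \emph{crowd} of a cell in frame $t$ is the set of packets that land in it and were not retracted in an earlier frame. The cell \emph{fires} if its crowd has at least $6F$ packets. Retract the crowds of all cells that fire.
\item \textbf{Grouping:} Take $\rho=F$ and $M=2m$. If a packet is retracted in frame $t$, its contact is the tail of the first link of its leg whose cell fires. Its group is named by the cluster of the contact and by $t$.
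\end{itemize}
A cell that fires is overloaded, so only endangered packets are retracted. Afterwards, fewer than $6F$ hops remain in every first-chance cell.

Each leg starts at the node where the previous leg ends. To process a frame, a packet therefore sends only $O(1)$ bits along its leg: whether it is already retracted, and whether a cell has fired so far. This takes $O(F)$ steps per frame and $O(K)$ steps in total.

\begin{claim}
\label{clm:crowds}
Let $a=\lceil L/F\rceil$. W.h.p.\ the following fails for every link $e$: there are first-chance cells $z_1,\dots,z_a$ on links of paths through $e$, and pairwise disjoint sets $A_1,\dots,A_a$ of $6F$ packets each, such that all packets of $A_i$ land in $z_i$ for every $i$.
\end{claim}
\begin{proof}
Fix $e$. There are at most $2mK^2\le L^3$ choices for each cell $z_i$, and then at most $\binom K{6F}$ choices for $A_i$. A packet lands in a given cell with probability at most $F/K$. Since the sets are disjoint, these $6Fa$ events are independent. Using $\binom K{6F}\le(3K/(6F))^{6F}$, the probability for $e$ is at most
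\[
\left(L^3\binom K{6F}\Big(\frac FK\Big)^{6F}\right)^{a}\le\big(L^3\,2^{-6F}\big)^a\le2^{-5Fa}\le n^{-5}.
\]
There are at most $n^2$ used links.
\end{proof}

\begin{claim}
\label{clm:groups}
W.h.p.\ every link is used by $O(\lambda L/F)$ groups.
\end{claim}
\begin{proof}
Fix a link $e$ and a color. From each group that uses $e$ and whose cluster has this color, pick a packet through $e$. Take the cell that defined the contact of this packet. That cell lies on a path through $e$, and its crowd has at least $6F$ packets.

These crowds are pairwise disjoint. For cells in different frames, this holds because the earlier crowd was retracted. Now consider two cells in the same frame. Their groups differ, so their tails lie in different clusters of the same color and have distance more than $F$ in $H$. A packet in both crowds would have both tails on its leg. That leg is a path in $H$ with at most $F$ links, a contradiction.

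By Claim~\ref{clm:crowds}, there are at most $\lceil L/F\rceil-1\le L/F$ such groups. There are $O(\lambda)$ colors.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
By Lemma~\ref{lem:trials} and Claim~\ref{clm:groups}, every cell has load at most $6F+O(\lambda^2L/F)$. This is $O(F)$ because $F\ge\lambda\sqrt L$. Sampling and retraction take $O(K)$ steps, the decomposition takes $O(F\lambda^9)$ steps, and the trials take $O(K+F\lambda^7+m\lambda^4)$ steps. Each of these terms is $O(K)$.
\end{proof}

\section{From Small Windows to Single Steps}
\label{sec:fine}
\begin{lemma}
\label{lem:fine}
Let $\sigma_0\ge1$ be a constant. Given a $(k,\sigma_0)$-smooth timetable of length $16K$, we can w.h.p.\ deliver all packets in $O(K)$ steps.
\end{lemma}

Cut the timetable into \emph{epochs} of $k$ consecutive times. In one epoch a packet has at most $k$ hops and a link has at most $\sigma_0k$ hops. We refine all epochs in parallel, with independent randomness. Along the way some hops are \emph{marked}. A marked hop stays in the timetable but is no longer counted in the smoothness condition.

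\subsection{Refining an Epoch}
Let $w^*$ be a constant that is sufficiently large in terms of $\sigma_0$. Define
\[
w_0=k,\qquad w_{j+1}=\lceil\sqrt{w_j}\,\rceil,\qquad \sigma_{j+1}=(1+w_j^{-1/8})\,\sigma_j,
\]
and let $J$ be the first index with $w_J\le w^*$. Read backwards, the $w_j$ grow doubly exponentially. Hence $J\le k$, $\sum_jw_j=O(k)$, and $\sigma_j\le2\sigma_0$ for all $j\le J$.

Before level $j$, the epoch has a timetable of length $T_j$ whose unmarked hops are $(w_j,\sigma_j)$-smooth. This holds for $j=0$ with $T_0=k$. To describe level $j<J$, write $w=w_j$. Blocks now have length $w^2$, and a segment again consists of the hops of one packet in one block. We set up the following LLL.
\begin{itemize}
\item \textbf{Variables:} Each segment $s$ has a uniform $U_s\in[w]$. If $s$ lies in block $\beta$, its hops move from time $t$ to time $t+\beta w+U_s$.
\item \textbf{Bad events:} For each link $e$ and each interval $I$ of $w_{j+1}$ new times, there is an event that more than $\sigma_{j+1}w_{j+1}$ unmarked hops on $e$ land in $I$. The tail of $e$ simulates it.
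\end{itemize}
Block $\beta$ is mapped into $[\beta(w^2+w),(\beta+1)(w^2+w))$. So every assignment gives a timetable, of length $T_{j+1}=T_j+w\lceil T_j/w^2\rceil\le(1+1/w)T_j+w$. It follows that $T_J=O(k)$.

The hops on $e$ that can land on a given new time come from one block and from $w$ consecutive old times. At most $\sigma_jw$ of them are unmarked, and each lands there with probability $1/w$. So the load in a bad event is a sum of independent indicators with mean at most $\sigma_jw_{j+1}$. By Lemma~\ref{lem:chernoff}, the event has probability at most $p=\exp(-w^{1/4}/3)$.

An event depends on at most $\sigma_jw\cdot w_{j+1}\le2\sigma_0w^2$ variables. A variable moves at most $w^2$ hops, and each hop can land in at most $2w$ intervals. So an event shares variables with at most $4\sigma_0w^5\le\Delta:=w^6$ events, including itself. Since $w>w^*$, we have $3\Delta p\le1/2$.

\myparagraph{Algorithm:} Let $x=\lfloor K/k^9\rfloor$ and $S=xk^7$. Note that $\sqrt L/\poly(\lambda)\le x\le L$.
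\begin{itemize}
\item \textbf{Initial sampling:} Sample all $U_s$.
\item \textbf{Resampling:} Repeat $S$ times. Every event becomes active independently with probability $1/\Delta$. An active event \emph{gets a turn} if no other active event shares a variable with it. An event that gets a turn and holds resamples its variables.
\item \textbf{Marking:} For each event that still holds, mark all hops that it counts.
\end{itemize}
After marking, the unmarked hops are $(w_{j+1},\sigma_{j+1})$-smooth, whatever the random choices were.

In an iteration, each segment counts the active events that depend on it, stopping at two, and announces the count. It then takes the OR of the requests to resample and broadcasts its new value. By Observation~\ref{obs:pipe} this takes $O(k)$ steps for all epochs together. All levels take $O(JSk)=O(xk^9)=O(K)$ steps.

\begin{claim}
\label{clm:MT}
Conditioned on all earlier levels, a fixed bad event $A$ holds after the resampling with probability at most $3k^62^{-x}$.
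\end{claim}
\begin{proof}
Suppose that $A$ holds at the end. Put $A_0=A$ and $t_0=S+1$. Given $A_i$ and $t_i$, let $t_{i+1}<t_i$ be the last earlier iteration in which some event $A_{i+1}$ sharing a variable with $A_i$ was resampled. Here $A_{i+1}=A_i$ is allowed. If there is no such iteration, put $t_{i+1}=0$ and stop. The event $A_i$ holds in all iterations strictly between $t_{i+1}$ and $t_i$. It is not resampled in them, so it gets no turn in them.

There are at most $\Delta$ choices for $A_1$. By Lemma~\ref{lem:MT}, the sequence reaches $A_x$ with probability at most $2\Delta2^{-x}$.

Otherwise it is one of at most $(S\Delta)^x\le2^{2\lambda x}$ shorter sequences of events and iterations. Each of them names at least $S-x$ iterations in which a specified event gets no turn. An event gets a turn with probability at least $\Delta^{-1}(1-1/\Delta)^{\Delta-1}\ge1/(3\Delta)$, and turns in different iterations are independent. Since $\Delta\le k^6$ and $k\ge\lambda^2$, this case has probability at most
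\[
2^{2\lambda x}\exp\Big(-\frac{S-x}{3\Delta}\Big)\le2^{2\lambda x}\exp(-xk/4)\le2^{-x}.\qedhere
\]
\end{proof}

\subsection{Executing the Timetable}
\begin{proof}[Proof of Lemma~\ref{lem:fine}]
Concatenate the refined epochs. The resulting timetable has length $T^*=O(K)$. At any one time, a link has at most $\sigma_Jw_J=O(1)$ unmarked hops and at most $\sigma_0k$ hops in total. Each link sorts its hops by time, breaking ties arbitrarily. It serves them in this order, each as soon as the packet is present.

A hop thus waits only for the previous hop of its packet and the previous hop on its link. A \emph{chain} is a sequence of hops in which each hop is one of these two predecessors of the next. Along a chain the times do not decrease, and they strictly increase whenever the link changes. So there is no cyclic waiting, and the number of steps equals the number of hops in a longest chain.

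Hops of a chain that have the same time lie on the same link. Hence a chain has $O(T^*)=O(K)$ unmarked hops, and at most $\sigma_0kT_J=O(k^2)$ marked hops in each epoch. It remains to bound the number of epochs in which it has a marked hop.

The successive links of a chain form a walk of at most $T^*$ used links. The number of such walks is at most $n^2(K+1)^{T^*}=2^{O(L+K\lambda)}$. Fix one walk $W$, and say that an epoch \emph{hits} $W$ if it marks a hop on a link of $W$. Over all levels, an epoch has $O(T^*Jk)\le L^2$ events on these links. By Claim~\ref{clm:MT}, it hits $W$ with probability at most $3L^2k^62^{-x}\le2^{-x/2}$. There are at most $K$ epochs, and they are independent. So at least $y$ of them hit $W$ with probability at most $2^K2^{-xy/2}$.

By a union bound, w.h.p.\ every walk is hit by $O((L+K\lambda)/x)$ epochs. The number of marked hops in any chain is then
\[
O\Big(k^2\cdot\frac{L+K\lambda}{x}\Big)=O\Big(\lambda^{22}\Big(\frac LK+\lambda\Big)\Big)=O(K),
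\]
because $K^2\ge\lambda^{22}L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Lemma~\ref{lem:top} gives an $(F,O(1))$-smooth timetable of length $4K$. Apply Lemma~\ref{lem:mid} to it with $w=h=F$. This takes $O(C+F\lambda^9)=O(K)$ steps and gives a $(k,O(1))$-smooth timetable of length $16K$. Lemma~\ref{lem:fine} now delivers the packets. The total is $O(K)=O(C+D+\lambda^{11}\sqrt L)$ steps.
\end{proof}

\section{The Lower Bound}
\label{sec:lower}
In this section $K$ is the parameter of Theorem~\ref{thm:lower}. By rounding down, we may assume that it is a power of two. Let $m$ be an integer with $2\le m\le K/(6\log K)$, to be chosen later.

\subsection{Sinkless Orientation with Levels}
Let $\cT$ be the following infinite bipartite tree. Its vertices are \emph{packets} and \emph{checkpoints}, and every edge has a level in $\{1,\dots,m\}$. A packet has one edge of each level. A checkpoint has $K$ edges, all of the same level. The automorphisms that preserve levels act transitively on the edges of each level. Vertices carry independent random labels, with one distribution for packets and one for checkpoints. Let $B(u,r)$ be the ball of radius $r$ in $\cT$, with $B(u,-1)=\emptyset$.

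\begin{definition}[rule]
In an \emph{$r$-rule}, each vertex $u$ on one side of $\cT$ \emph{claims} a subset of its edges, as a function of the labels in $B(u,r)$. This function commutes with the automorphisms that preserve levels. The rule has \emph{error} at most $p$ if each vertex on the claiming side claims nothing with probability at most $p$, and each vertex on the other side has all its edges claimed with probability at most $p$.
\end{definition}

The next lemma is the round elimination argument of Brandt et al.\ \cite{BFH16}, in the simplified forms of \cite{CHLPU20,BKK23}. We include the proof because our tree has two degrees and its levels are given as input.

\begin{lemma}
\label{lem:RE}
Every $r$-rule has error at least $\exp(-(K+1)^{r+2})$.
\end{lemma}
\begin{proof}
Let $\kappa=K+1$. Take an $r$-rule with $r\ge0$ and error at most $p\in(0,1]$, and put $q=p^{1/\kappa}$. We define an $(r-1)$-rule for the other side. A vertex $v$ claims the edge $uv$ if, conditioned on the labels in $B(v,r-1)$, the vertex $u$ claims it in the old rule with probability at most $q$.

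The sets $B(u,r)\setminus B(v,r-1)$ are disjoint for different neighbors $u$ of $v$. So the old claims on the edges of $v$ are conditionally independent. If $v$ claims nothing, then with conditional probability at least $q^K$ all its edges are claimed in the old rule. Hence $v$ claims nothing with probability at most $p/q^K=q$.

Suppose that all edges of $u$ are claimed in the new rule. Then either $u$ claims nothing in the old rule, or one of its edges is claimed in both rules. By definition, the latter has probability at most $q$ for each edge. The total is at most $p+Kq\le\kappa q$. So the new rule has error at most $\kappa p^{1/\kappa}$.

After $r+1$ such steps we have a $(-1)$-rule with error at most $\kappa^2p^{\kappa^{-(r+1)}}$. A $(-1)$-rule is deterministic, and by symmetry it claims a union of levels. If the packets claim, then either they claim nothing or some checkpoint has all its edges claimed. If the checkpoints claim, then either one of them claims nothing or every packet has all its edges claimed. So the error is $1$, and $p\ge\kappa^{-2\kappa^{r+1}}\ge\exp(-\kappa^{r+2})$.
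\end{proof}

\subsection{From Schedules to Orientations}
\myparagraph{The network.}
Replace each checkpoint $v$ by a link $e_v$ and two complete binary trees with $K$ leaves. One tree leads into the tail of $e_v$, and the other leads out of its head. Every packet has a uniform key in $[0,1]$. The $K$ packets of $v$ are assigned to the leaves of each tree in the order of their keys.

Let $h=\lfloor K/(2m)\rfloor\ge K/(4m)$. A packet visits its checkpoints $v_1,\dots,v_m$ in the order of their levels. At $v_i$ it enters through its leaf, crosses $e_{v_i}$, and exits through its other leaf. If $i<m$, a private path of $h$ links then takes it to its leaf at $v_{i+1}$. The network is a tree of maximum degree three. The congestion is $K$, and the dilation is at most $m(2\log K+1)+mh\le K$.

The nodes of the binary trees belong to their checkpoint, and the inner nodes of the private paths belong to their packet. The label of a vertex of $\cT$ consists of the random bits of its nodes and of independent uniform IDs from $[n^3]$ for them. The label of a packet also contains its own ID and its key.

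\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Run the algorithm on this infinite network for $T=mK/2$ steps, with parameters $n$ and $C=D=K$. If its action is ever undefined, for instance because of a repeated ID, the node stays idle. Call a packet \emph{late} if it is not delivered in these $T$ steps.

Let $t_i$ be the step in which a packet $P$ crosses $e_{v_i}$, with $t_i=\infty$ if it does not cross. Let $P$ claim its edge of level $i$ if
\[
(i-1)K/2<t_i\le iK/2.
\]
A link carries one packet per step, so at most $K/2$ edges of a checkpoint are claimed. If $P$ is not late, then $t_m\le mK/2$. Let $i$ be the least index with $t_i\le iK/2$. Either $i=1$ or $t_i>t_{i-1}>(i-1)K/2$, so $P$ claims its edge of level $i$.

The movement of $P$ in the first $T$ steps depends only on the initial states of the nodes within distance $T$ of its path. Checkpoints at distance $2j$ in $\cT$ are at distance at least $jh$ in the network. So these nodes belong to vertices within distance $2T/h+O(1)$ of $P$ in $\cT$. Their initial states, including the complete paths through them, depend on labels at most $O(1)$ further away. The claims therefore form an $r$-rule with $r=O(m^2)$. By symmetry, all packets are late with the same probability, and this probability bounds the error of the rule. Lemma~\ref{lem:RE} gives
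\[
\Pr(P\text{ is late})\ge\exp\big(-K^{O(m^2)}\big).
\]

Now keep only the packets in $B(P,r+1)$, with their private paths and their checkpoints. This is a finite instance of size $K^{O(m^2)}$ in which $P$ behaves as before for $T$ steps. Choose
\[
m=\left\lfloor c'\min\left\{\frac K{\log K},\ \sqrt{\frac{\log\log n}{\log K}}\right\}\right\rfloor
\]
for a small constant $c'>0$. If $m<2$, a single path of length $K$ proves the theorem for $c\le c'/4$. Otherwise the finite instance has size at most $\log n$, and $P$ is late with probability at least $n^{-1/3}$.

Take $\lceil\sqrt n\,\rceil$ copies of the finite instance with independent labels. With probability $1-o(1)$, all node IDs are distinct, all packet IDs are distinct, and some packet is late. By averaging, we can fix the keys and distinct IDs so that some packet is late with probability at least $1/2$ over the random bits. On this instance the algorithm needs more than $mK/2$ steps with probability at least $1/2$.
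\end{proof}

\appendix
\section{Supplementary Results}
\label{app}

\subsection*{Concentration Bounds}
\begin{lemma}[Chernoff]
\label{lem:chernoff}
Let $Z$ be a sum of independent indicators with mean at most $\mu$. For $z>0$ we have $\Pr(Z\ge z)\le(3\mu/z)^z$, which is at most $2^{-z}$ if $z\ge6\mu$. For $0<\eta\le1$ we have $\Pr(Z>(1+\eta)\mu)\le\exp(-\eta^2\mu/3)$.
\end{lemma}

\subsection*{Scheduling with Large Congestion or Dilation}
\begin{theorem}[\cite{OR97}]
\label{thm:OR}
For every constant $\varepsilon>0$ there is a randomized local-control protocol that w.h.p.\ delivers packets along given simple paths, in any network, in $O(C+D+\log^{1+\varepsilon}n)$ steps.
\end{theorem}
We use this only with $\varepsilon=1$ and $\max\{C,D\}\ge\log^2n$.

\subsection*{Network Decomposition}
\begin{theorem}[{\cite[Theorem 3.4]{MU21}}]
\label{thm:ND}
Consider a graph with at most $N$ nodes and unique IDs from a space of size exponential in $N$, where an ID fits into a message. For every $\rho\ge1$, a deterministic \CONGEST algorithm with $O(\rho\log^9N)$ rounds partitions the nodes into clusters with $O(\log N)$ colors, such that distinct clusters of the same color have distance more than $\rho$. Each cluster has a unique ID and a rooted Steiner tree of diameter $O(\rho\log^3N)$, and each edge lies in $O(\log^4N)$ of these trees. Nodes know their cluster and, for each tree that contains them, their incident tree edges and the direction to the root.
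\end{theorem}

\subsection*{Witness Trees}
\begin{lemma}[\cite{MT10}]
\label{lem:MT}
Suppose that every bad event has probability at most $p$ and shares variables with at most $\Delta$ events, including itself, where $3\Delta p\le1/2$. Sample all variables, and then repeatedly resample events that hold, in any order. Fix an event $A_1$. With probability at most $2^{1-x}$, there are resamplings of events $A_x,\dots,A_2,A_1$, in this order, such that consecutive events share a variable.
\end{lemma}
Indeed, the witness tree of the last of these resamplings has at least $x$ vertices. There are at most $(3\Delta)^s$ proper witness trees with $s$ vertices and root $A_1$. By the witness tree lemma of \cite{MT10}, each occurs with probability at most $p^s$. Summing over $s\ge x$ gives the bound. Simultaneous resamplings of events with disjoint variables can be ordered arbitrarily.

\end{document}
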